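# Holomorphic discs and the canonical bundle: an ampleness criterion for all compact complex manifolds, and logarithmic general type from hyperbolicity at one point

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Wu and Yau [WY] proved that a projective manifold with a Kähler metric of negative holomorphic sectional curvature has ample canonical bundle. Yang and Zheng [YZ] asked how much of this survives without a Kähler metric. Behind their question lie the conjectures of Kobayashi and Lang [La] that hyperbolicity forces positivity of the canonical bundle. The best previous results are these.

- OpenAI [O] proved that a compact hyperbolic Kähler manifold has ample canonical bundle; see also [Iw].
- Qin and Tian [QT] removed the Kähler assumption. They also proved that a compact space in Fujiki's class with a generically finite map to a compact hyperbolic space is of general type.
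- Zhang [Z] proved that $K_X$ is big if $X$ is compact Kähler, $K_X$ is nef, and the Kobayashi indicatrix is bounded at one point. He asked whether nefness can be dropped [Z, Question 1.3].
- For open varieties, logarithmic general type was known under additional hypotheses, such as a Kähler metric with holomorphic sectional curvature at most $-1$ (Guenancia [Gu]).

We prove two theorems. The first replaces hyperbolicity by a condition that is necessary as well as sufficient.

Let $(X,h)$ be a compact connected Hermitian manifold of dimension $n\ge1$. A *closed disc* is a map $f$ into $X$ that is holomorphic near the closed unit disc $\overline{\mathbb D}$. Put
$$A_\gamma(f)=\int_{\mathbb D}f^*\gamma,\qquad L(f)=\int_{\partial\mathbb D}|f'|_h\,|dz|.$$
Following Duval [Du], an *Ahlfors current* is a limit of currents $f_{j*}[\mathbb D]/A_h(f_j)$, where the $f_j$ are closed discs with $L(f_j)/A_h(f_j)\to0$. Such currents are positive and closed.

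**Theorem A.** *Let $X$ be any compact connected complex manifold, and let $\theta$ be the curvature form of a smooth metric on $K_X$. The following are equivalent.*

1. *$K_X$ is ample. In particular, $X$ is projective.*
2. *$\langle\Gamma,\theta\rangle>0$ for every Ahlfors current $\Gamma$.*
3. *There are $c,C>0$ such that every closed disc satisfies*
$$A_\theta(f)\ge cA_h(f)-CL(f).\tag{1}$$

A compact hyperbolic manifold has no Ahlfors currents [Du]. So the ampleness theorems of [O] and [QT] are the case where condition 2 is vacuous. There is no analogous criterion for nefness: on a Hopf surface, $K_X$ has degree zero on all closed currents but is not nef.

**Corollary 1.** *Let $H$ and $\mathrm{Ric}$ be the Chern holomorphic sectional curvature and first Ricci curvature of a compact Hermitian manifold $X$. If $\lambda\,\mathrm{Ric}+\lambda'H<0$ on unit vectors for some constants $\lambda,\lambda'\ge0$, then $K_X$ is ample. In particular, this holds if $H\le0$ and $\mathrm{Ric}(v)<0$ for every unit vector with $H(v)=0$.*

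For Kähler metrics this is due to Chu, Lee and Tam [CLT].

The second theorem needs hyperbolicity at only one point, and allows a boundary.

**Theorem B.** *Let $X$ be a compact connected Kähler manifold, $D$ a simple normal crossing divisor (possibly empty), and $U=X\setminus D$. Suppose that for one point $x\in U$,*
$$\sup\{|f'(0)| : f:\mathbb D\to U\text{ holomorphic},\ f(0)=x\}<\infty .$$
*Then $K_X+D$ is big.*

The case $D=\emptyset$ answers Zhang's question. The general case gives the implication from hyperbolicity to general type in the logarithmic form of Lang's conjecture.

**Corollary 2.** *Let $U$ be a quasi-projective variety that is Kobayashi hyperbolic modulo a proper closed subvariety $Z$, possibly empty. Then every positive-dimensional irreducible closed subvariety of $U$ not contained in $Z$ is of logarithmic general type.*

We do not settle the conjectures of [YZ] on quasi-negative or nonpositive curvature for non-Kähler manifolds. Theorem A reduces the quasi-negative ones to excluding Ahlfors currents of nonpositive canonical degree.

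**Method.** We use the idea of [O]: take an extremal disc and vary it along a holomorphic frame that is unitary on the boundary. A Green energy penalty and duality with Gauduchon metrics are also used in [QT], where the derivative bound holds uniformly on an open set of centres. Three ingredients are new:

- a penalty whose second variation is supported in a thin boundary collar, with an estimate valid for arbitrary discs (Lemma 2);
- a recentring argument that replaces Brody's derivative bound (§7);
- a plurisubharmonic function of $f'(0)$ that allows $x$ to lie in the base locus (§6).

## 2. Setting and standard facts

Put $dd^c=\frac i{2\pi}\partial\bar\partial$. We identify $\gamma=\frac i{2\pi}\sum\gamma_{jk}dz_j\wedge d\bar z_k$ with the Hermitian form $\gamma[v]=\sum\gamma_{jk}v_j\bar v_k$. Planar integrals are against Lebesgue measure $dA$, and $\operatorname{av}$ is the mean over $\partial\mathbb D$. Write $f_r(z)=f(rz)$ and
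$$T_\gamma(f)=\int_{\mathbb D}\log|z|^{-2}f^*\gamma=2\int_0^1A_\gamma(f_r)\frac{dr}r .$$
If $f^*\gamma=dd^c\Phi$, Jensen's formula gives $T_\gamma(f)=\operatorname{av}\Phi-\Phi(0)$.

Let $\mathcal T=T_X(-\log D)$ and fix a Hermitian metric $g_0$ on it. Let $\theta$ be the curvature form of the induced metric on $K_X+D$. By Stokes' theorem, conditions 2 and 3 of Theorem A do not depend on this choice. Determinants of Hermitian forms on $\mathcal T$ are taken relative to $g_0$. Forms on $T_X$ are restricted to $\mathcal T$ through the natural map $\mathcal T\to T_X$.

We treat two cases together. In each we fix closed forms $\alpha\ge\theta$ and $\beta$.

- **Case A.** $D=\emptyset$, $g_0=h$, inequality (1) holds, and $\alpha=\beta=\theta$.
- **Case B.** $h$ is Kähler, $g_0=h$ at $x$, $\beta=h$, and $\alpha=\theta+\tau h$ with $\tau\ge0$.

In both cases (1) holds with $\beta$ in place of $\theta$. From now on closed discs take values in $U$.

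**Definition.** A smooth function $\varphi$ on $X$ is a *supersolution* if there is a smooth Hermitian metric $g$ on $\mathcal T$ with
$$\alpha+dd^c\varphi\le g,\qquad \det g\le e^\varphi .$$
Given $\varphi$, put
$$S(f)=T_\alpha(f)+\operatorname{av}(\varphi\circ f)=\varphi(f(0))+T_{\alpha+dd^c\varphi}(f).$$
Our aim is to bound $S$ from below, independently of the supersolution.

We use the following known results.

**(F1)** There are $\varepsilon_0,C>0$ such that $A_h(f)\le\varepsilon_0$ implies $|f'(0)|^2\le CA_h(f)$ [MS, Lemma 4.3.1]. Hence a sequence of discs of bounded area has a subsequence converging locally smoothly off a finite set. Area at least $\varepsilon_0$ concentrates at each point of this set. The limit extends holomorphically across it, by Bishop's extension theorem applied to the graph.

**(F2)** A smooth Hermitian holomorphic bundle on a closed disc has a holomorphic frame that is orthonormal on the boundary (Wiener–Masani factorization; see [Do]).

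**(F3)** The holomorphic maps of class $W^{1,4}$ from the disc to a complex manifold form a complex Banach manifold. Its tangent space at $f$ consists of the holomorphic $W^{1,4}$ sections of the pulled-back tangent bundle [F, Theorem 1.1].

**(F4)** Let $\Theta$ be a closed positive $(1,1)$-current whose absolutely continuous part satisfies $\int_X\Theta_{ac}^n>0$. If $X$ is compact Kähler, the class of $\Theta$ is big, that is, it contains a Kähler current [B]. If $X$ is any compact complex manifold and $\Theta$ is the curvature of a singular metric on a line bundle, that bundle is big [P, Theorem 1.3].

Let $\mathcal H_x$ be the set of holomorphic maps $f:\mathbb D\to U$ with $f(0)=x$ and $|f'|_h\in L^4$. These extend continuously to maps $\overline{\mathbb D}\to X$.

**Lemma 1.** *Let $f\in\mathcal H_x$, and let $V$ be a holomorphic $W^{1,4}$ section of $f^*\mathcal T$ with $V(0)=0$. There is a family $f^t\in\mathcal H_x$, holomorphic in $t$ in the $W^{1,4}$ sense, with $f^0=f$ and $\partial_tf^t|_{t=0}=V$.*

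*Proof.* Let $s_1,\dots,s_l$ be the sections defining the components $D_j$ of $D$. Let $\widehat X\to X$ be the fibre product of the $\mathbb C^*$-bundles of the $\mathcal O(D_j)$. Define $q:\widehat X\to\mathbb C^l$ by $q(y,\xi)=(s_j(y)/\xi_j)_j$. This is a submersion, and $\ker dq$ is the pullback of $\mathcal T$.

Holomorphic $W^{1,4}$ bundles on the closed disc are trivial, and surjections between them split. So $f$ lifts to a disc $\hat f$ in $\widehat X$, and composition with $q$ is a split submersion of the Banach manifolds in (F3). Its level set through $\hat f$ has as tangent space the holomorphic $W^{1,4}$ sections of $f^*\mathcal T$.

On this level set, evaluation at $0$ is a submersion to a fibre of $q$. Take a holomorphic curve tangent to $V$ in the fibre of the evaluation, and project it to $X$. The resulting open discs avoid $D$, because $q\circ\hat f$ is unchanged. ∎

## 3. A section controlled in a collar

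Let $0<s\le1/100$ and $\mathcal A=\{1-3s<|z|<1\}$. Fix a smooth probability density $p_0$ supported in $[1,2]$, and put $p(r)=s^{-1}p_0((1-r)/s)$. For a functional $\Psi$ on closed discs, set
$$\langle\Psi\rangle(f)=\int\Psi(f_r)\,p(r)\,dr .$$
Let $\nu$ be the rotation-invariant probability measure with radial law $p$. Its density is at most $C/s$. Define
$$Y(f)=s^3\int_{\mathcal A}|f'|^4,\qquad a(f)=a_s(f)=sA_h(f)+Y(f),$$
$$Q(V)=\frac1s\int_{\mathcal A}\Big[(1+s^4|f'|^4)|V|^2+s^2(1+s^2|f'|^2)|\nabla V|^2\Big].$$
Here $f'$ is measured with $h$, and $V$ with $g_0$ and its Chern connection. For a metric $g$ on $\mathcal T$, put $S_g(f)=T_\theta(f)+\operatorname{av}(\log\det g\circ f)$.

**Lemma 2.** *There is an absolute constant $C_*$, and for each $g$ a constant $C_g$ independent of $s$ and $f$, with the following property. Every $f\in\mathcal H_x$ admits a holomorphic $W^{1,4}$ section $V$ of $f^*\mathcal T$ with $V(0)=0$ and*
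$$\int|V|_g^2\,d\nu\le C_*,\qquad Q(V)\le C_g,\qquad n\log|V'(0)|^2\ge-\langle S_g\rangle(f)-C_g\,a(f).$$

*Proof.* Put $r_1=1+2s$ and $\Delta=\{|z|<r_1\}$. Extend $f$ to $F\in W^{1,4}(\Delta,X)$ by setting $F(z)=f(1/\bar z)$ for $|z|>1$.

We first argue as if $F$ were smooth. We use holomorphicity of $F$ only on $|z|\le1-s$, and write $|dF|$ in place of $|f'|$ in $Q$. Step 4 removes the smoothness assumption.

Let $G(z,\zeta)=\log\big(|r_1^2-\bar\zeta z|^2/(r_1^2|z-\zeta|^2)\big)$ be the Green function of $\Delta$. Put
$$\mu=\big(|dF|^2+s^2|dF|^4\,1_{\{|z|>1-3s\}}\big)dA,\qquad w(z)=\int G(z,\zeta)\,d\mu(\zeta).$$
Then $s\mu(\Delta)\le Ca(f)$.

*Step 1: the frame.* The pullback of the Chern connection of $g$ makes $F^*\mathcal T$ a Hermitian holomorphic bundle, with curvature bounded by $C_g\mu$. Let $e_1,\dots,e_n$ be the frame given by (F2). The function $\log|e_i|_g^2-C_gw$ is subharmonic and vanishes on $\partial\Delta$. Hence
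$$|e_i|_g^2\le e^{C_gw}.\tag{2}$$

Put $\theta_g=\theta+dd^c\log\det g$. Then $dd^c\log|e_1\wedge\dots\wedge e_n|^2_g=F^*\theta_g$, so
$$\log|e_1\wedge\dots\wedge e_n|^2_{g_0}(0)=-\log\det g(x)-\int_\Delta G(0,\cdot)\,F^*\theta_g .$$
Replacing $G(0,z)$ by $\int\log^+(r^2/|z|^2)\,p(r)\,dr$ turns the right side into $-\langle S_g\rangle(f)$. The two weights differ by at most $Cs$. By Hadamard's inequality, some $e=e_i$ therefore satisfies
$$n\log|e(0)|^2\ge-\langle S_g\rangle(f)-C_g\,a(f).\tag{3}$$

*Step 2: reduction to a weighted $L^2$ norm.* Let $\mathcal A^+=\{1-4s<|z|<1+s\}$. For $z\in\mathcal A^+$, let $\sigma(z)$ be the largest $\sigma\le s/4$ such that
$$\sigma^2\int_{B(z,\sigma)}|dF|^4\le\varepsilon_1 .$$
We fix $\varepsilon_1$ so small that, by Morrey's inequality, $F$ maps such a ball into one chart of a fixed finite atlas trivializing $\mathcal T$. The function $\sigma$ is 1-Lipschitz.

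Rescale $B(z,\sigma)$ to unit size. A holomorphic section $V$ then satisfies an equation $\bar\partial V=bV$ with $\|b\|_{L^4}\le C_g$. Interior elliptic estimates give
$$\sup_{B(z,\sigma/4)}|V|^2+\sigma\|\nabla V\|^2_{L^4(B(z,\sigma/4))}\le C_g\,\sigma^{-2}\int_{B(z,\sigma/2)}|V|^2 .$$
Since $\sigma$ is 1-Lipschitz, $\mathcal A$ has a Whitney cover by balls $B(z,\sigma(z)/4)$ whose doubles have bounded overlap. Summing over the cover and using Hölder's inequality, we get
$$Q(V)\le\frac{C_g}s\int_{\mathcal A^+}|V|_g^2\,(s/\sigma)^4 .\tag{4}$$

We claim that $\sigma=\sigma(z)<s/4$ implies $\mu(B(z,2\sigma))\ge c$. If $B(z,\sigma)\subset\{|\zeta|>1-3s\}$, this follows from the quartic term in $\mu$. Otherwise $F$ is holomorphic on $B(z,2\sigma)$, and the claim follows from (F1).

On $B(z,2\sigma)$ we have $G(z,\cdot)\ge2\log(s/2\sigma)$. So $(s/\sigma)^4\le Ce^{Cw}$ on $\mathcal A^+$. Combining this with (2) and (4), we find $K=K(g)$ such that, for $u$ holomorphic on $\Delta$ and $V=zue$,
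$$\int|V|_g^2\,d\nu\le\frac Cs\int_{\mathcal A^+}|u|^2e^{Kw},\qquad Q(V)\le\frac{C_g}s\int_{\mathcal A^+}|u|^2e^{Kw}.\tag{5}$$
The first constant $C$ is absolute.

*Step 3: choice of $u$.* Let $z\in\mathcal A^+$ and $|\zeta|<1-10s$, and put $z'=z/r_1$, $\zeta'=\zeta/r_1$. Then $|z'-\zeta'|\ge\frac12(1-|\zeta'|)\ge1-|z'|$. It follows that $|1-\bar\zeta'z'|\le3|z'-\zeta'|$, and
$$G(z,\zeta)=\log\Big(1+\frac{(1-|z'|^2)(1-|\zeta'|^2)}{|z'-\zeta'|^2}\Big)\le108\,s\operatorname{Re}\frac{1+\bar\zeta'z'}{1-\bar\zeta'z'} .$$
Define $\widetilde G(z,\zeta)$, for all $z\in\Delta$, to be the last expression when $|\zeta|<1-10s$, and $G(z,\zeta)$ otherwise. Put $\psi=-K\int\widetilde G(\cdot,\zeta)\,d\mu(\zeta)$. Then $\psi$ is subharmonic on $\Delta$ and harmonic on $|z|<1-10s$. Moreover,
$$\psi\le-Kw\ \text{ on }\mathcal A^+,\qquad \psi(0)\ge-CKs\mu(\Delta)\ge-C_g\,a(f).$$

On $|z|<1-10s$ write $\psi=\log|u_0|^2$ with $u_0$ holomorphic. Choose a cutoff $\chi_0$ equal to 1 on $|z|\le1-12s$ and to 0 on $|z|\ge1-11s$, with $|d\chi_0|\le C/s$.

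The function $|z|^{2/s}$ is at most $e^4$ on $\Delta$, and its Laplacian is at least $cs^{-2}$ on the support of $d\chi_0$. Hörmander's estimate with weight $\psi+|z|^{2/s}+\log|z|^2$ gives a solution of $\bar\partial v=u_0\bar\partial\chi_0$ with
$$\int_\Delta|v|^2e^{-\psi}|z|^{-2}\le Cs,$$
where $C$ is absolute. In particular $v(0)=0$. The holomorphic function $u=\chi_0u_0-v$ thus satisfies $|u(0)|^2=e^{\psi(0)}$ and $\int_{\mathcal A^+}|u|^2e^{Kw}\le Cs$. By (3) and (5), $V=zue$ has the required properties.

*Step 4: approximation.* Approximate $F$ in $W^{1,4}$ by smooth maps $F_j$ equal to $F$ on $|z|\le1-s$, and construct sections $V_j$ as above. The radii $\sigma$ are bounded below uniformly in $j$, so Step 2 bounds $V_j$ in $W^{1,4}(\mathcal A)$. The maximum principle in a holomorphic trivialization over $|z|\le1-s$ bounds $V_j$ on the rest of $\mathbb D$. A subsequence converges uniformly, and weakly in $W^{1,4}(\mathbb D)$, to a holomorphic section of $f^*\mathcal T$. All three estimates pass to the limit. ∎

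## 4. The variational problem

Fix a supersolution $\varphi$ with metric $g$, so that $S\ge S_g$. Fix also $x\in U$ and $R>0$. We use the following function $\rho$ on $T_xU$, and write $\rho(f)=\rho(f'(0))$.

- In Case A, $\rho(v)=\min(|v|^2/R^2,1)$.
- In Case B, $\rho(v)=|v|^2/R^2+P(v)$. Here $P=b\log\sum|P_j|^2+\text{const}$, with $b>0$ and the $P_j$ homogeneous polynomials of one degree, not all zero. We assume that $P\le0$ on $|v|\le R$, that all discs centred at $x$ have $|f'(0)|<R$, and that $S-\rho$ is bounded below on closed discs centred at $x$.

In both cases $\rho(f)\le1$. Where $|v|<R$ and $\rho$ is finite, $\rho$ is smooth with Levi form at least $R^{-2}|\cdot|^2$.

By (1) for $\beta$ and Hölder's inequality,
$$s\langle A_\beta\rangle\ge c\,sA_h-C(Y^{1/4}+Y^{1/2}).$$
Young's inequality then gives $C_1,c_1>0$ such that, for all $\Lambda\ge1$ and all $s$,
$$E(f):=s\langle A_\beta\rangle(f)+\Lambda Y(f)+C_1\Lambda^{-1/3}\ge c_1a(f).\tag{6}$$

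Let $I(f)=\iint G_{\mathbb D}(z,\zeta)\,f^*h(z)\,f^*h(\zeta)\ge0$ be the Green energy of a closed disc, where $G_{\mathbb D}$ is the Green function of $\mathbb D$. On $\mathcal H_x$ consider
$$J=\langle S-\rho\rangle+\delta E+\varepsilon\langle I\rangle,$$
where $\delta>0$, with $\varepsilon=0$ in Case A and $\varepsilon>0$ in Case B.

**Lemma 3.** *In Case A every closed disc satisfies*
$$T_\theta(f)\ge cT_h(f)-C\log(2+A_h(f)).\tag{7}$$
*Moreover, for each $M$ there is $R(M)$ such that $|f'(0)|\ge R(M)/2$ implies $T_\theta(f_r)\ge M$ for some $r\le1/2$.*

*Proof.* Write $A(r)=A_h(f_r)$ and $T(r)=T_h(f_r)$. Let $r_0$ be the largest $r\le1$ with $A(r)\le\varepsilon_0$. By (F1), $T(r_0)\le C$. Cauchy–Schwarz gives $L(f_r)^2\le CrA'(r)$. So for $r>r_0$, (1) yields
$$A_\theta(f_r)\ge\tfrac c2A(r)-CrA'(r)/A(r).$$
Integrating against $2\,dr/r$ over $[r_0,1]$ proves (7).

By (F1), $A(r)\ge\varepsilon_0$ for $r\ge C/|f'(0)|$. Hence $T(1/4)\to\infty$ uniformly as $|f'(0)|\to\infty$. Once $T(1/4)\ge1$, we have $\int_{1/4}^{1/2}T'/T^2\le1$. So some $r\in[1/4,1/2]$ has $A(r)=rT'(r)/2\le T(r)^2$. Applying (7) to $f_r$ proves the second assertion. ∎

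**Lemma 4.** *$J$ attains a finite minimum on $\mathcal H_x$.*

*Proof.* By (6), together with (7) in Case A, $J$ is bounded below and $a(f_j)$ is bounded along a minimizing sequence. By (F1) we may assume that $f_j\to f$ off a finite concentration set $Z$. The bound on $Y$ forces $Z\subset\{|z|\le1-3s\}$. Fatou's lemma gives $Y(f)\le\liminf Y(f_j)$.

In Case B, $\langle I\rangle(f_j)$ is bounded. The Green function is infinite on the diagonal, so $Z$ is empty. Since $f(0)=x\notin D$, Hurwitz's theorem gives $f(\mathbb D)\subset U$. All terms of $J$ other than $Y$ converge, so $f$ is a minimizer.

In Case A, (7) bounds $\langle T_h\rangle(f_j)$, so $0\notin Z$. After passing to a subsequence,
$$f_j^*\theta\to f^*\theta+\sum_{z\in Z}b_z\delta_z .$$
Applying (1) to small discs around $z$, and letting their radii tend to zero, shows that $b_z\ge0$. Both $\langle T_\theta\rangle$ and $\langle A_\theta\rangle$ integrate $f^*\theta$ against nonnegative weights. The terms involving $\varphi$ and $\rho$ converge. Hence $J(f)\le\liminf J(f_j)$. ∎

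**Lemma 5.** *Let $f$ minimize $J$, with $|f'(0)|<R$. In Case B assume also $a(f)\le1$. Then*
$$\langle S\rangle(f)\ge-n\log\big(2R^2(C_*+\delta\Lambda C_g+\varepsilon C_{g,s})\big)-C_g\,a(f).$$

*Proof.* Take $V$ from Lemma 2 and the family $F(z,t)=f^t(z)$ from Lemma 1. We estimate $\partial_t\partial_{\bar t}$ of each term of $J$ at $t=0$.

For a closed form $\gamma$, write $F^*\gamma=dd^c\Phi$, so that $\Phi_{t\bar t}=\gamma[V]$. Since $V(0)=0$, Jensen's formula gives
$$\langle S\rangle_{t\bar t}=\int(\alpha+dd^c\varphi)[V]\,d\nu\le C_* .$$
With $\chi(z)=\int_{|z|}^1p$, integration by parts gives
$$s\langle A_\beta\rangle_{t\bar t}=\frac s\pi\int\chi_{z\bar z}\,\beta[V]\le CQ(V).$$
Differentiating in holomorphic coordinates gives
$$Y_{t\bar t}\le Cs^3\int_{\mathcal A}\big(|f'|^2|\nabla V|^2+|f'|^4|V|^2\big)\le CQ(V).$$
Thus $E_{t\bar t}\le\Lambda C_g$. Also $\langle\rho\rangle_{t\bar t}\ge|V'(0)|^2/(2R^2)$.

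It remains to treat $I$ in Case B. Consider a holomorphic family of closed discs with $F^*h=dd^c\Phi$. Let $w$ solve $w_{z\bar z}=-\Phi_{z\bar z}$ with $w=0$ on $\partial\mathbb D$. Then $\pi I=\int w\,\Phi_{z\bar z}$, and symmetry of the Green function gives
$$\frac\pi2I_{t\bar t}=\int w\,\Phi_{t\bar tz\bar z}+\int w_{\bar t}\,\Phi_{tz\bar z}.$$
By Green's formula, the first integral equals
$$-\int|f'|^2|V|_h^2+\frac14\int_{\partial\mathbb D}|\nabla w|\,|V|_h^2\,|dz|.$$
The second equals both $\int|w_{t\bar z}|^2$ and $-\int\overline{w_{t\bar z}}\,\Phi_{t\bar z}$. By Cauchy–Schwarz it is at most $\int|\Phi_{t\bar z}|^2\le\int|f'|^2|V|_h^2$. Hence
$$I_{t\bar t}\le\operatorname{av}\big(|\nabla w|\,|V|_h^2\big).$$

Apply this to the discs $(f^t)_r$ with $r\in[1-2s,1-s]$. Since $a(f)\le1$, the area of $f$ is at most $1/s$, and (F1) bounds $|f'|$ in terms of $s$ on $1-\frac52s\le|z|\le1-\frac s2$. So $|\nabla w|\le C_s$ on $\partial\mathbb D$, and $\langle I\rangle_{t\bar t}\le C_{g,s}$.

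At a minimum $J_{t\bar t}\ge0$. Therefore $|V'(0)|^2\le2R^2(C_*+\delta\Lambda C_g+\varepsilon C_{g,s})$. The last estimate of Lemma 2 and $S\ge S_g$ finish the proof. ∎

**Proposition 6.** *Suppose that the infimum $m_x$ of $S-\rho$ over closed discs centred at $x$ is finite. Then there are $s$ and $f\in\mathcal H_x$ such that $\langle S\rangle(f)\le m_x+2$ and*
$$|f'(0)|\ge R\qquad\text{or}\qquad\langle S\rangle(f)\ge-C_0 .$$
*Here $C_0=n\log(2R^2(C_*+2))+1$ does not depend on $\alpha$, $\varphi$, $g$ or $P$.*

*Proof.* Choose the parameters in the following order.

1. Choose $\Lambda$ so large that $\eta=(C_1+1)\Lambda^{-1/3}$ satisfies $\eta\le1$ and $\eta/c_1\le\min(1,1/C_g)$.
2. Choose $\delta\le1$ with $\delta\Lambda C_g\le1$.
3. Choose a closed disc $k$ centred at $x$ with $(S-\rho)(k)<m_x+\delta\Lambda^{-1/3}$.
4. As $s\to0$, we have $\langle S-\rho\rangle(k)\to(S-\rho)(k)$ and $E(k)\to C_1\Lambda^{-1/3}$. So we can choose $s$, and then $\varepsilon$, with $J(k)\le m_x+\delta\eta$ and $\varepsilon C_{g,s}\le1$.

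Let $f$ minimize $J$. Then $\langle S\rangle(f)\le m_x+2$. Since $\langle S-\rho\rangle(f)\ge m_x$, we also have $E(f)\le\eta$. So $a(f)\le\eta/c_1$ by (6), and Lemma 5 gives the result. ∎

## 5. From supersolutions to bigness

Let $\mathfrak m$ be normalized Lebesgue measure on a coordinate ball $B\Subset U$. We regard a real $(n-1,n-1)$-form $\xi$ as a field of Hermitian matrices in $h$-unitary frames, through $\gamma\wedge\xi=\operatorname{tr}(\gamma\xi)h^n$. For $\xi>0$ put
$$\mathcal M(\xi)=\exp\Big(\frac1n\int\log\det\xi\,d\mathfrak m\Big).$$
This function is concave and homogeneous of degree one.

**Lemma 7.** *(a) Suppose that every supersolution satisfies $\int\varphi\,d\mathfrak m\ge-C_2$. Then there is $c_2>0$, depending on $C_2$ but not on $\alpha$, such that*
$$\int_X\alpha\wedge\xi\ge c_2\mathcal M(\xi)\quad\text{for all smooth }\xi>0\text{ with }dd^c\xi=0.\tag{8}$$
*(b) If (8) holds, there is a positive current $\Theta=\alpha+dd^cu$ with $\int_X\Theta_{ac}^n>0$.*

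*Proof.* (a) A smooth $\varphi$ is a supersolution provided that $\det(\alpha+dd^c\varphi)<e^\varphi$ wherever $\alpha+dd^c\varphi$ is positive definite on $\mathcal T$. To obtain $g$, take the positive part of this form relative to $g_0$, add a small multiple of $g_0$, and smooth the result.

The operator $\psi\mapsto dd^c\psi\wedge\xi$ is elliptic of index zero, and its kernel consists of the constants. Since $dd^c\xi=0$, we can solve
$$(\alpha+dd^c\psi)\wedge\xi=b\,h^n,\qquad b=\int\alpha\wedge\xi\Big/\int h^n .$$
If $b\le0$, then $\alpha+dd^c\psi$ is nowhere positive definite. In that case $\psi-C$ is a supersolution for every $C$, which is impossible. So $b>0$.

For a constant $c_0>0$, consider the equation
$$(\alpha+dd^c\varphi)\wedge\xi=c_0(e^\varphi\det\xi)^{1/n}h^n .$$
For large $C$, the functions $\psi-C$ and $\psi+C$ are lower and upper barriers. Monotone iteration gives a smooth solution $\varphi$. If $c_0$ is small, depending only on $h$ and $g_0$, the arithmetic–geometric mean inequality shows that $\varphi$ is a supersolution. Integrating the equation and using Jensen's inequality gives
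$$\int\alpha\wedge\xi\ge c\int(e^\varphi\det\xi)^{1/n}d\mathfrak m\ge c\,e^{-C_2/n}\mathcal M(\xi).$$

(b) We follow the duality argument of Lamari [Lm]. Consider pairs $(\xi,y)$ with $\xi$ continuous and $y\in\mathbb R$. By (8), the open convex set $\{\xi>0,\ y<c_2\mathcal M(\xi)\}$ misses the subspace
$$\Big\{\Big(\xi,\int\alpha\wedge\xi\Big):\xi\text{ smooth},\ dd^c\xi=0\Big\}.$$
By Hahn–Banach, some closed hyperplane contains the subspace and misses the open set. Because Gauduchon metrics exist, this hyperplane is the graph of a current $\Theta$. Then $\Theta(\xi)\ge c_2\mathcal M(\xi)$ for all $\xi>0$, so $\Theta$ is positive. Also $\Theta-\alpha$ annihilates the $dd^c$-closed forms, so it is $dd^c$-exact.

By Lusin's theorem, the inequality extends to bounded Borel forms $\xi\ge h^{n-1}$. Suppose that $\Theta_{ac}$ is degenerate on a subset of $B$ of positive measure. We may take this set to be null for the singular part of $\Theta$. Let $\xi_1$ be the projection onto $\ker\Theta_{ac}$ on this set, and zero elsewhere. Along $\xi=h^{n-1}+j\xi_1$, the value $\Theta(\xi)$ is constant while $\mathcal M(\xi)\to\infty$. This contradiction shows that $\Theta_{ac}>0$ almost everywhere on $B$. ∎

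## 6. Proof of Theorem B

Choose $R$ larger than the supremum in the hypothesis. Choose coordinates centred at $x$ and unitary at $x$, and a small ball $B$ centred at $x$. Put
$$\tau_0=\inf\{\tau\ge0:[\theta+\tau h]\text{ is big}\}.$$
Let $\tau_0<\tau\le\tau_0+1$ and $\alpha=\theta+\tau h$.

By Demailly's regularization [De], there is $u\le0$ with $\alpha+dd^cu\ge0$ and with analytic singularities. Thus, near $x$,
$$u=b\log\sum|u_j|^2+O(1),$$
with $b>0$ and the $u_j$ holomorphic. Let $d\ge0$ be the least vanishing order of the $u_j$ at $x$, and let $P_j$ be their homogeneous parts of degree $d$. Put $P=b\log\sum|P_j|^2+\text{const}$, normalized by $\max_{|v|\le R}P=0$.

The Lelong number $bd$ is bounded by a constant times $\int\alpha\wedge h^{n-1}$, hence independently of $\tau$. For a log-homogeneous plurisubharmonic function, the maximum and the mean on a sphere differ by at most a dimensional constant times the degree. Therefore
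$$\int P\,d\mathfrak m\ge-C,\quad\text{with $C$ independent of }\tau.\tag{9}$$

Let $f$ be a closed disc centred at $x$ with $P(f'(0))>-\infty$, and write $f^*\alpha=dd^c\Phi$. The function $\Phi+u\circ f-bd\log|z|^2$ is subharmonic off $0$ and bounded near $0$. It extends subharmonically, with value at least $\Phi(0)+P(f'(0))-C_\tau$ at $0$. The mean value inequality and $u\le0$ give
$$T_\alpha(f)\ge P(f'(0))-C_\tau .$$

Hence, for every supersolution $\varphi$, the functional $S-\rho$ is bounded below, and the assumptions of Case B in §4 hold. The first alternative in Proposition 6 is excluded by the choice of $R$. So $m_x\ge-C_0-2$, and
$$S(f)\ge P(f'(0))-C_0-2$$
for all closed discs centred at $x$. This bound no longer involves $C_\tau$.

Apply it to the discs $z\mapsto zv$ with $v\in B$, and integrate in $v$. By (9), we get $\int\varphi\,d\mathfrak m\ge-C_2$, with $C_2$ independent of $\varphi$ and $\tau$. By Lemma 7(a), (8) holds with $c_2$ independent of $\tau$. Letting $\tau\downarrow\tau_0$, it holds for $\theta+\tau_0h$.

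By Lemma 7(b) and (F4), the class $[\theta+\tau_0h]$ is big. Bigness is an open condition, so $\tau_0=0$. Thus $K_X+D$ is big. ∎

*Proof of Corollary 2.* Let $W\not\subset Z$ be such a subvariety. Choose a resolution $\widetilde W\to W$ and a projective simple normal crossing compactification of $\widetilde W$. Let $x\in W\setminus Z$ be a smooth point near which the resolution is an isomorphism.

The Kobayashi pseudodistance $d_U(x,\cdot)$ is continuous and positive on the boundary of a small neighbourhood of $x$, so it is bounded below there. Hence there is $r>0$ such that every disc centred at $x$ maps $\{|z|<r\}$ into this neighbourhood. Cauchy's estimate gives the hypothesis of Theorem B for $\widetilde W$. ∎

## 7. Proof of Theorem A

Condition 1 implies condition 2, since $\theta$ can be chosen positive.

If condition 3 fails, there are closed discs with $A_\theta(f_j)<A_h(f_j)/j-jL(f_j)$. Since $A_\theta\ge-CA_h$, we have $L(f_j)/A_h(f_j)\to0$. A subsequence yields an Ahlfors current with $\langle\Gamma,\theta\rangle\le0$. So condition 2 implies condition 3.

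Now assume condition 3, so that we are in Case A. Let $\phi_b(z)=(z+b)/(1+\bar bz)$. Averaging the Green and Poisson kernels over the circle $|b|=r$ gives, for every closed disc and every $\varphi$,
$$S(f)=T_\theta(f_r)+\operatorname*{mean}_{|b|=r}S(f\circ\phi_b).$$
Lemma 3 therefore gives
$$|f'(0)|\ge R(M)/2\ \Longrightarrow\ S(f)\ge M+\inf_{|b|\le1/2}S(f\circ\phi_b).\tag{10}$$
So a disc with large derivative at its centre can be improved by recentring.

**Step 1: $T_\theta$ is bounded below on all closed discs.** Take for $\varphi$ a large constant, which is a supersolution. For $N\ge100$ put
$$m(N)=\inf\{S(f): f\text{ a closed disc with any centre},\ a_{1/N}(f)\le1\}.$$
We have $a_{s'}\le(s'/s)a_s$ for $s'\le s$, so $m$ is nonincreasing.

By (7), there is $C_3$ such that $m(N)+C_3\log N\to+\infty$. By nearly minimizing this function on a half-line, we find arbitrarily large $N$ with
$$m(N')\ge m(N)-C_3\log(N'/N)-1\quad\text{for all }N'\ge N.\tag{11}$$
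Fix such an $N$ and put $s=1/N$. Choose a closed disc $k$ with $a_s(k)\le1$ and $S(k)\le m(N)+1$, and put $x=k(0)$.

Let $f$ minimize $J$ with $\delta=\Lambda=1$ and $R=R(M)$, where $M$ will be chosen below. Until then, constants are independent of both $N$ and $M$. We have $E(k)\le C$ and $|\langle S\rangle(k)-S(k)|\le CsA_h(k)\le C$. Since $0\le\rho\le1$, the inequality $J(f)\le J(k)$ gives
$$\langle S\rangle(f)+c_1a\le m(N)+C,\qquad a=a_s(f).\tag{12}$$

Let $r\in[1-2s,1-s]$, $|b|\le1/2$ and $s'\le s/10$. Since $|\phi_b'|\le3$, the map $r\phi_b$ sends the collar of width $3s'$ into $\mathcal A$, and
$$a_{s'}(f_r\circ\phi_b)\le9(s'/s)\,a .$$
Taking $s'=s/(10(1+a))$ and using (11), we get
$$S(f_r\circ\phi_b)\ge m(N)-C_3\log(1+a)-C.\tag{13}$$

With $b=0$, (12) and (13) show that $a\le C$. If $|f'(0)|\ge R$, then (10) applies to every $f_r$. Together with (12) and (13), it gives $M\le C$. Fix $M$ larger than this constant, so that $|f'(0)|<R$.

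Lemma 5 now bounds $\langle S\rangle(f)$ below independently of $N$. By (12), $m(N)\ge-C$ for arbitrarily large $N$. Every closed disc satisfies $a_{1/N}\le1$ for large $N$, so Step 1 follows.

**Step 2: $K_X$ is big.** Let $\varphi$ be any supersolution. By Step 1, the infimum $m_*$ of $S$ over all closed discs is finite. Let $x$ be the centre of a disc with $S\le m_*+1$, and take $R=R(4)$. Then $m_x\le m_*+1$, so Proposition 6 gives $f$ with $\langle S\rangle(f)\le m_*+3$.

If $|f'(0)|\ge R$, then (10) would give $\langle S\rangle(f)\ge m_*+4$. So the second alternative holds, and $m_*\ge-C_0-3$. Testing on constant discs gives $\varphi\ge-C_0-3$ on $X$. This bound is independent of $\varphi$. By Lemma 7 and (F4), $K_X$ is big.

**Step 3: $K_X$ is ample.** First, $K_X$ has nonnegative degree on every compact curve. Otherwise, on the normalization of some curve, we would have $\theta+dd^c\psi=-\omega$ with $\psi$ smooth and $\omega$ an area form. The values of $T_\omega$ are unbounded on discs in the universal cover. So $T_\theta$ would be unbounded below, contradicting Step 1.

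Since $K_X$ is big, $X$ is Moishezon and has a smooth projective modification $\pi:X'\to X$. The bundle $\pi^*K_X$ is nef and big. Its section ring is the canonical ring of $X'$, which is finitely generated [BCHM]. A nef and big line bundle with finitely generated section ring is semiample [Lz, Theorem 2.3.15]. Hence a multiple of $K_X$ is the pullback of an ample bundle under a bimeromorphic morphism $q:X\to X_{\rm can}$ to the canonical model.

The variety $X_{\rm can}$ has canonical singularities. So the fibres of the resolution $q\circ\pi$ are rationally chain connected [HM, Corollary 1.5]. A positive-dimensional fibre of $q$ would therefore contain a rational curve of canonical degree zero. Large discs in $\mathbb C\subset\mathbb P^1$ would then violate (1). So $q$ is finite, and $K_X$ is ample. ∎

## 8. Proof of Corollary 1

Give a closed disc the metric induced by $f$, and suppose first that $f$ is an immersion. Let $A$ be its area, $L$ its boundary length and $\kappa$ its Gauss curvature. By the Gauss equation, $\kappa\le c_0H(f')\le C$, where $c_0>0$ is a normalizing constant.

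Let $\Omega_t$ be the set of points at distance greater than $t$ from the boundary, and let $\ell(t)$ be the length of $\partial\Omega_t$. The complement of $\Omega_t$ is connected, so $\chi(\Omega_t)\ge0$. The Fiala–Hartman inequality [H] gives, for almost every $t$,
$$0\le\ell(t)\le L+\int_0^t\Big(\int_{\Omega_u}\kappa-2\pi\chi(\Omega_u)\Big)du\le L+c_0\int_0^t\Big(\int_{\Omega_u}H(f')\Big)du ,$$
where the inner integrals are against the induced area.

It follows that $\ell(t)\le L+CtA$. So $\mathbb D\setminus\Omega_t$ has area at most $tL+Ct^2A$. Substituting this back gives, for $0<t\le1$,
$$-\int_{\mathbb D}H(f')\,f^*h\le C(L/t+t^2A).$$
For a general $f$, apply this argument to the immersion $z\mapsto(f(z),\eta z)$ into $X\times\mathbb C$, and let $\eta\to0$.

Consequently, along any sequence of discs defining an Ahlfors current $\Gamma$, the lower limit of the mean of $H(f')$ is nonnegative. By compactness, $\lambda\,\mathrm{Ric}+\lambda'H\le-c<0$. If $\lambda=0$, there is no Ahlfors current. If $\lambda>0$, then $\langle\Gamma,\theta\rangle>0$, because $\theta$ can be taken to be a positive multiple of $-\mathrm{Ric}$. In both cases Theorem A applies.

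For the last assertion of the corollary, take $\lambda'=1$ and $\lambda>0$ small. ∎
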